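\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tg}{\mathfrak{t}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Spf}{\mathrm{Spf}\,}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\ord}{\mathrm{ord}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Definition}[theorem]{Definition}

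\begin{document}
\title{Derived Galois deformation rings act on chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Galatius and Venkatesh defined a simplicial Galois deformation ring $\cR$. Assuming two conjectures, they used patching to make $\pi_*\cR$ act on the homology of an arithmetic group. They asked for a direct construction, and for an action of $\cR$ itself on the chain complex.

We give both. When all Taylor--Wiles primes ramify at once, the derived ring becomes a usual ring and the homology becomes a single module; $\cR$ and the chain complex are their bar constructions. For the ordinary cohomology of $\GL_n$ over a CM field, under hypotheses on the prime and the residual representation, no conjecture is needed. The integral chain complex is then canonically an $\cR$-module, and it is free if the local deformation problems are unobstructed.
\end{abstract}
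\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{}
Let $Y$ be an arithmetic manifold of dimension $2q+\delta$, where $\delta$ is the defect of the underlying group. Let $\m$ be a maximal ideal of its Hecke algebra whose mod $p$ Galois representation $\rb$ is irreducible, and let $C$ be the $\m$-part of the $p$-adic chain complex of $Y$. One expects the homology of $C$ to be spread over the degrees $q,\dots,q+\delta$. Galatius and Venkatesh \cite{GV} proposed an explanation: Mazur's deformation ring of $\rb$ is $\pi_0$ of a pro-simplicial ring $\cR$, whose higher homotopy groups should produce the higher homology.

Their evidence is a free action of $\pi_*\cR$ on $H_*(C)$. It rests on two conjectures, one on local-global compatibility and one on vanishing of homology, and it is extracted from a Taylor--Wiles limit. In \cite[\S1.1]{GV} they ask for a direct construction and for an action of $\cR$ on $C$. The latter is also predicted by the categorical form of the Langlands correspondence \cite[\S4.7]{Zhu}. We answer both questions, and do so unconditionally for a family of groups of unbounded defect.

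\begin{quote}
\emph{Main theorem.} Let $Y$ belong to $\GL_n$ over a CM field, let $\m$ be ordinary, and assume the conditions of Case II in \S\ref{setup} (chiefly: $p$ splits completely, and $\rb$ has large image and is generic at $p$). For every weight and every tame level, $C$ has the structure of an $\cR$-module, canonical up to a contractible choice. If the local deformation problems at the bad primes are unobstructed, then for some $m$
\[ C\simeq \cR^{\oplus m}[q]\quad\text{as $\cR$-modules.}\]
The same holds for the split groups over $\Q$ treated in \cite{GV}, assuming the conjectures used there.
\end{quote}

The exact statements are Theorems \ref{main} and \ref{uncond}. We allow torsion in the homology and congruences between eigenclasses, and we do not need any class of characteristic zero.

\subsection{Overview of the construction}
Let $k$ be the residue field and $W=W(k)$. Each Taylor--Wiles prime $v$ has a finite $p$-group $\Delta_v$ of diamond operators. Instead of selecting small sets of such primes and patching, we use them all. Put $\Delta=\prod_v\Delta_v$ and $\Lambda=W[[\Delta]]$. Two things happen at this infinite level.
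\begin{itemize}
\item The derived deformation ring is homotopy discrete. It is therefore Mazur's ring $\R$ for the infinitely ramified Galois group.
\item The homology is concentrated in degree $q$, where it is a $p$-torsion-free $\R$-module $M$.
\end{itemize}
Returning to the original level means taking derived $\Delta$-coinvariants, and bar constructions compute these:
\begin{equation}\label{bar}
\cR\simeq\big([i]\mapsto \R[[\Delta^i]]\big),\qquad C[-q]\simeq\big([i]\mapsto M[[\Delta^i]]\big).
\end{equation}
The second simplicial object is visibly a module over the first. This is the action.

For $\GL_1$, the manifold $Y$ is a union of tori with fundamental group the global units. Concentration in one degree is then Chevalley's theorem that the units become $p$-divisible in the tame congruence tower. Its counterpart in the tower at $p$ is Leopoldt's conjecture. In the same way, the two statements above are tame counterparts of Mazur's dimension conjecture and of the Calegari--Emerton conjecture \cite{CE}. The ring $\Lambda$ is not Noetherian, and modulo $p$ its standard generators are nilpotent. It nevertheless has long regular sequences (Lemma \ref{koszul}), and the Taylor--Wiles condition shows that the relations defining $\R$ form one.

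\subsection{Arithmetic results}
The construction requires vanishing outside $[q,q+\delta]$. It requires local-global compatibility only up to nilpotents, except in the single degree $q$. For $\GL_n$ we obtain both requirements from one source.

The degree shifting of \cite{ACC} makes the highest nonzero cohomology group, in degree $j$ say, congruent to ordinary cusp forms on $\mathrm{U}(n,n)$. This gives compatibility in that degree with no nilpotent ideal. By the method of Ribet and Wiles, it also gives many classes in a Selmer group of the Asai representation, with a local condition at $p$ that shrinks as $j$ grows. The Euler characteristic of this Selmer group is $q+\delta+1-j$. If $j>q+\delta$, a suitable twist makes the Selmer group too small, which is a contradiction.

Several things remain open. For general groups our result is conditional. We say nothing about Mazur's conjecture for a finite set of primes, or about freeness at obstructed levels. We compute $m$ only when there is a class of characteristic zero.

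\subsection{Earlier work}
Some hypotheses of \cite{GV} were relaxed by Cai \cite{Cai}, and ordinary derived deformation rings were studied by Cai and Tilouine \cite{CT}. After inverting $p$, there are actions on cohomology due to Hansen and Thorne \cite{HT} and to Molin \cite{Mo}. Molin allows much more general behaviour at $p$ than we do; his action depends \emph{a priori} on patching choices. All of these are actions on homology groups. In \cite{GV}, independence of choices is deduced from the derived Hecke algebra \cite{Ve}, in the absence of congruences.

Our commutative algebra is a non-Noetherian form of that of Calegari and Geraghty \cite{CG}. It uses the acyclicity lemma of Peskine and Szpiro and a theorem of Nagata. The use of Nagata's theorem in a freeness criterion without patching is due to Brochard, Iyengar and Khare \cite{BIK}. Infinitely ramified deformations go back to Ramakrishna \cite{Ra}. Sections \ref{lift} and \ref{verify} depend essentially on \cite{ACC,CS,CGH}. The Fitting ideal argument there is that of Wiles \cite{Wi}, in the language of \cite{BC1}, and the auxiliary primes are chosen as in Mazur--Rubin \cite{MR}. For $n=2$, vanishing was studied by another method by Gholami \cite{Gh}.

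\subsection{Overview of the paper}
\S\ref{notation} fixes notation and hypotheses. \S\ref{algebra} is pure algebra. \S\ref{infinite} treats the deformation ring at infinite level, and \S\ref{action} constructs the action. \S\ref{lift} and \S\ref{verify}, which use no homotopy theory, verify the hypotheses for $\GL_n$.

\section{Number-theoretic notation}\label{notation}

\subsection{General setup}\label{setup}
Let $k$ be a finite field of characteristic $p>2$, and $W=W(k)$. Let $F$ be a number field, $S$ a finite set of finite places containing those above $p$, and $\Sigma=\{v\in S:v\nmid p\}$. We write $\Gamma_F$ for the absolute Galois group, $\Gamma_S$ for its quotient unramified outside $S\cup\{\infty\}$, and $\epsilon$ for the cyclotomic character.

Let $\mathbf G/F$ be a split reductive group with maximal torus $\mathbf T$. Let $G/W$ be its dual, and $\g=\mathrm{Lie}(G_k)$. Let $Y=Y(K)$ be the arithmetic manifold of level $K=\prod K_v$, and $\rb:\Gamma_S\to G(k)$ the representation attached to $\m$. We consider two cases.

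\medskip\noindent\textbf{Case I.} This is the setting of \cite{GV}. Here $F=\Q$, the group $G$ is adjoint, the coefficients are trivial, and $K$ is hyperspecial outside $\Sigma$. The prime $p$ exceeds the order of the Weyl group and divides the order of no isotropy group of $Y$. The representation $\rb$ is odd and satisfies (a), (c), (d) of \cite[\S10]{GV}: it has big image, $H^0(\Q_p,\g)=H^2(\Q_p,\g)=0$, and there is an unobstructed crystalline condition at $p$. We impose nothing at $\Sigma$.

\medskip\noindent\textbf{Case II.} Here $\mathbf G=\GL_n$ with $n\ge2$. The field $F$ is CM, with conjugation $c$. It contains an imaginary quadratic field $F_0$, and $g=[F^+:\Q]\ge2$. Thus
\[q=gn(n-1)/2,\qquad \delta=gn-1.\]
The prime $p>2n$ splits completely in $F$. The set $S$ consists of all places above some set of rational primes that includes those ramified in $F$. The level is Iwahori at $p$, and $K^p\subset\GL_n(\widehat{\mathcal O}_F^p)$ is neat and hyperspecial outside $\Sigma$. The coefficients are the standard lattice $V_\lambda$ in an algebraic representation of any dominant weight $\lambda$.

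We normalize Hecke operators as in \cite{ACC}, and let them act on homology so that Poincar\'e duality is equivariant. The ideal $\m$ is a maximal ideal of the ordinary Hecke algebra, which includes the $U_p$-operators. So for $v\mid p$ the restriction $\rb|_{\Gamma_{F_v}}$ is upper triangular, with specified diagonal characters $\bar\chi_{v,1},\dots,\bar\chi_{v,n}$. We take $k$ to contain all eigenvalues of $\rb$, and assume:
\begin{enumerate}[(a)]
\item The group $H=\rb(\Gamma_{F(\zeta_p)})$ is enormous, $(\rb,\rb^c)$ maps $\Gamma_{F(\zeta_p)}$ onto $H\times H$, and $h\otimes h'$ has a simple eigenvalue for some $h,h'\in H$.
\item $\rb$ is decomposed generic. That is, there is a prime $l\ne p$, split completely in $F$, above which $\rb$ is unramified and no two Frobenius eigenvalues have ratio $l$.
\item $\bar\chi_{v,i}/\bar\chi_{v,i'}\ne1,\bar\epsilon$ for $v\mid p$ and $i\neq i'$.
\end{enumerate}
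Recall that $H$ is \emph{enormous} if it is absolutely irreducible, has no nontrivial $p$-group quotient, satisfies $H^0(H,\mathfrak{sl}_n)=H^1(H,\mathfrak{sl}_n)=0$, and each simple submodule of $\mathfrak{sl}_n$ has a nonzero vector fixed by a regular semisimple element of $H$. For large $p$, condition (a) holds if the joint image is $\mathrm{SL}_n(\F_p)^2$ or $(\mathrm{Sym}^{n-1}\mathrm{SL}_2(\F_p))^2$.

\subsection{Deformation functors}
We use the formalism of \cite{GV}, which applies over any number field. A profinite local ring means an inverse limit $A$ of finite local $W$-algebras with residue field $k$, and $\Spf A$ is the functor that it represents on simplicial Artin rings. We write $\tg^i$ for the cohomology of a tangent complex.

For a finite set $Q$ disjoint from $S$, let $\cF_Q$ be the derived deformation functor of $\rb$ on $\Gamma_{S\cup Q}$, with a local condition at $p$ and none elsewhere \cite[\S5, \S9]{GV}. In Case II we divide out the center as in \cite[\S5.4]{GV}. Let $\R_Q$ be the corresponding usual deformation ring, and let $\cR$ represent $\cF_\emptyset$.

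The local condition in Case I is the crystalline one. In Case II it is the functor of upper triangular deformations whose $i$th diagonal character is $\epsilon^{-h_{v,i}}$ on inertia, where $h_{v,i}=\lambda_{v,n+1-i}+i-1$. In both cases its tangent cohomology is $H^0(F_v,\g)$ in degree $-1$, a subspace $L_v\subset H^1(F_v,\g)$ in degree $0$, and zero otherwise. In Case II this follows from (c), and $\dim L_v=\dim H^0(F_v,\g)+n(n-1)/2$.

Since $H^0(F,\g^*(1))=0$, global duality and the Euler characteristic formula give
\begin{equation}\label{euler}
\tg^i\cR=0\quad(i\ne0,1),\qquad \dim\tg^1\cR-\dim\tg^0\cR=\delta.
\end{equation}
Let $\Sel^*\subset H^1(\Gamma_S,\g^*(1))$ be the finite group of classes lying in $L_v^\perp$ for all $v\mid p$.

\subsection{Taylor--Wiles primes}
Fix a finite set $S_1$ of places outside $S$ whose Hecke operators separate the eigensystem of $\rb$ from the others on $Y$. A \emph{Taylor--Wiles prime} is a place $v\notin S\cup S_1$ with $\mathrm Nv\equiv1\pmod p$, such that $\rb(\Frob_v)$ is conjugate to a strongly regular element $t_v$ of the split torus. A \emph{datum} $\cQ$ is a set of these primes, possibly infinite, with a choice of $t_v$ for each. In Case II we require all such sets to be $c$-stable and to lie above rational primes split in $F_0$. The letter $Q$ denotes a finite datum.

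\begin{Definition}
A datum $\cQ$ is \emph{sufficient} if, for each $N$ and each nonzero $\xi\in\Sel^*$, there is $v\in\cQ$ with $\mathrm Nv\equiv1\pmod{p^N}$ and $\xi|_{F_v}\ne0$.
\end{Definition}

Deleting finitely many primes preserves sufficiency.

\begin{Lemma}
The set of all Taylor--Wiles primes is sufficient.
\end{Lemma}
\begin{proof}
For Case I see \cite[\S6.7]{GV}. In Case II let $\Omega$ be the extension of $F(\zeta_{p^N})$ cut out by $\rb$ and $\rb^c$; its group is $H\times H$. The groups $H^1(H\times H,\g)$ and $H^1(F(\zeta_{p^N})/F,k(1))$ vanish. So $\xi(\Gamma_\Omega)$ spans a nonzero $H$-submodule of $\g\cong\g^*$, and some regular semisimple $h\in H$ fixes a nonzero vector in it.

Choose $\sigma\in\Gamma_{F(\zeta_{p^N})}$ with image $(h,h)$. Then $\xi(\gamma\sigma)\notin(\sigma-1)\g$ for some $\gamma\in\Gamma_\Omega$. A place $v$ of degree one with Frobenius close to $\gamma\sigma$, taken together with $v^c$, does what is needed.
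\end{proof}

Let $\Delta_v$ be the $p$-part of $\mathbf T(\F_v)$. Put $\Delta_Q=\prod_{v\in Q}\Delta_v$ and $\Lambda_Q=W[\Delta_Q]$. By \cite[\S8]{GV}, restriction to inertia maps the local deformation functor at $v$ to $\Spf W[\Delta_v]$, with homotopy fiber the unramified functor. Hence there are maps $\cF_Q\to\Spf\Lambda_Q$, functorial in $Q$, such that
\begin{equation}\label{cart}
\cF_Q\simeq\cF_{Q'}\times^h_{\Spf\Lambda_{Q'}}\Spf\Lambda_Q\qquad(Q\subset Q').
\end{equation}

\subsection{Complexes and hypotheses}\label{hyp}
Let $Y_Q$ be the usual $\Delta_Q$-cover of the manifold with Iwahori level at $Q$. Let $C_Q$ be the summand of its chain complex cut out by $\m$ and the $U_v$-eigenvalues $t_v$, and put $C=C_\emptyset$.

To make $C_Q$ strictly functorial in $Q$, take cochains with Pontryagin dual coefficients, localize using the operators at $S_1$ and $Q$ (and at $p$ in Case II), and dualize. The complex $C_Q$ is perfect over $\Lambda_Q$, and push-forward induces
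\begin{equation}\label{descent}
C_{Q'}\otimes^L_{\Lambda_{Q'}}\Lambda_Q\simeq C_Q\qquad(Q\subset Q');
\end{equation}
see \cite[\S6]{KT} and \cite[\S13]{GV}.

Let $\T_Q\subset\End_{D(\Lambda_Q)}(C_Q)$ be the commutative local $\Lambda_Q$-algebra generated by the Hecke operators, and $\T'_Q$ its image in $\End\,H_q(C_Q)$. We isolate three hypotheses.
\begin{itemize}
\item[(V)] $H_i(C\otimes^L_Wk)=0$ for $i\notin[q,q+\delta]$.
\item[(H1)] There are an integer $e$ and, for each $Q$, an ideal $J_Q\subset\T_Q$ with $J_Q^e=0$ and a local $\Lambda_Q$-algebra map $\R_Q\to\T_Q/J_Q$.
\item[(H2)] There are local $W$-algebra maps $\R_Q\to\T'_Q$ that match Frobenius elements with Hecke operators, away from the residue characteristics of $S\cup Q$. They agree with the maps of (H1) modulo $J_Q$, and they make $H_q(C_{Q'})\to H_q(C_Q)$ linear over $\R_{Q'}$.
\end{itemize}
In Case I these are the conjectures assumed in \cite{GV}. For (V) see \S13.1 there. For (H1) and (H2), with $J_Q=0$, see Conjecture 6.1 and Assumption 2 there, read for the full group $\Delta_v$ at each Taylor--Wiles prime. In Case II we shall prove all three.

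\section{Some commutative algebra}\label{algebra}

Write $K(f;P)$ for the Koszul complex of a finite sequence $f$ in a ring $P$, and $H_i(f;P)$ for its homology. The sequence is \emph{Koszul regular} if $H_i(f;P)=0$ for $i>0$. Tor and Ext are taken over abstract rings.

\begin{Lemma}\label{koszul}
Let $B$ be a profinite local ring, $\Delta=\prod_\alpha\langle\gamma_\alpha\rangle$ a product of nontrivial finite cyclic $p$-groups, and $P=B[[\Delta]]$. Put $y_\alpha=\gamma_\alpha-1$, and let $\partial_\alpha:P\to k$ be the coefficient of $y_\alpha$ modulo $\m_B$. Let $f_1,\dots,f_h\in\m_P$.

Suppose that for each $N$ there are $h$ indices $\alpha$, with each $\gamma_\alpha$ of order at least $p^N$, for which the matrix $(\partial_\alpha f_i)$ is invertible. Then $f$ is Koszul regular, and it is a regular sequence.
\end{Lemma}
\begin{proof}
By compactness $H_i(f;P)=\varprojlim_JH_i(f;P/J)$, where $J$ runs over open ideals. Fix $J\supset\m_P^m$. We show that $H_i(f;P)\to H_i(f;P/J)$ is zero for $i>0$.

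Choose indices $1,\dots,h$ as in the hypothesis, of orders $p^{n_\alpha}$ with $n_\alpha\ge2m$. Put $\omega_n(y)=(1+y)^{p^n}-1$. Then
\[P=P'[[y_1,\dots,y_h]]/(\omega_{n_\alpha}(y_\alpha)),\]
where $P'$ is the completed group algebra over $B$ of the other factors. With $J'=J\cap P'$, the map $P\to P/J$ factors through
\[\bar P=(P'/J')[[y_1,\dots,y_h]]/(\omega_m(y_\alpha)).\]
Lift $f$ to $P'[[y]]$. By the formal inverse function theorem $P'[[y]]=P'[[f]]$. So $K(f;P'[[y]])$ resolves $P'$, by a map sending $y_\alpha$ to some $\eta_\alpha\in\m_{P'}$. The $\omega$'s also form regular sequences. Computing the Koszul homology of $(f,\omega)$ in two ways gives
\[H_i(f;P)=H_i\big((\omega_{n_\alpha}(\eta_\alpha));P'\big),\qquad H_i(f;\bar P)=H_i\big((\omega_m(\eta_\alpha));P'/J'\big).\]
The map between these groups multiplies the $\alpha$th Koszul generator by $(\omega_{n_\alpha}/\omega_m)(\eta_\alpha)$. This element lies in $\m_{P'}^{n_\alpha-m}\subset J'$, so the map vanishes in positive degrees.

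The hypothesis passes to each initial segment of $f$. So each initial segment is Koszul regular, and $f$ is a regular sequence.
\end{proof}

In the next two lemmas $\Lambda$ is any profinite local ring, $P=\Lambda[[x_1,\dots,x_a]]$, and $f_1,\dots,f_{a+\delta}\in\m_P$.

\begin{Lemma}\label{acyclic}
Suppose that $f$ is Koszul regular. Let $E$ be a minimal complex of finite free $\Lambda$-modules in homological degrees $[0,\delta]$. Suppose that there is a continuous $\Lambda$-algebra map $P\to\End_{D(\Lambda)}(E)$ that kills a power of the ideal $(f)$. Then $H_i(E)=0$ for $i>0$.
\end{Lemma}
\begin{proof}
Represent $x_i$ by a chain map, with characteristic polynomial $u_i\in\Lambda[X]$. Since $x_i$ is nilpotent on $E\otimes k$, the polynomial $u_i$ is distinguished. By Weierstrass division the $u_i(x_i)$ form a regular sequence $u$ in $P$. The quotient $P_1=\Lambda[x]/(u)$ is finite free over $\Lambda$, with $\Hom_\Lambda(P_1,\Lambda)\cong P_1$. By Cayley--Hamilton, $P$ acts on $H_*(E)$ through $P_1$.

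The complex $K(f;P_1)\simeq K(u;P/(f))$ has homology in degrees at most $a$. So the cochain Koszul complex $K^\bullet(f;P_1)$ has cohomology in degrees at least $\delta$.

Let $N$ be a $P_1$-module killed by a power of $(f)$. Suppose that $i$ is least with $\Ext^i_{P_1}(N,P_1)\ne0$. The $i$th cohomology of
\[K^\bullet(f;\mathrm{RHom}_{P_1}(N,P_1))\simeq\mathrm{RHom}_{P_1}(N,K^\bullet(f;P_1))\]
is the submodule of this Ext group killed by $(f)$, which is nonzero. Thus $i\ge\delta$. Consequently
\[\Ext^i_\Lambda(N,\Lambda)=\Ext^i_{P_1}(N,P_1)=0\qquad(i<\delta).\]
Now suppose that the highest nonzero homology $N=H_j(E)$ has $j>0$. Then $\Ext_\Lambda^{i-j}(N,E_i)=0$ for all $i\le\delta$, so every map $N[j]\to E$ in $D(\Lambda)$ is zero. But the truncation map induces the identity on $H_j$, a contradiction.
\end{proof}

\begin{Lemma}\label{free}
Suppose that $f$ is a regular sequence, linearly independent in $\m_P/\m_P^2$. Let $M$ be a profinite module over $R=P/(f)$ that has a finite free resolution of length at most $\delta$ over $\Lambda$. Then $M$ is finite free over $R$.
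\end{Lemma}
\begin{proof}
We have $M\otimes^L_Pk\simeq K(x;M)\otimes^L_\Lambda k$. Hence $\Tor_i^P(M,k)=0$ for $i>a+\delta$.

Put $P'=P/(f_1)$. Since $f_1$ is a nonzerodivisor, for $i\ge1$ we have
\[\Tor_i^{P'}(M,\m_P/f_1\m_P)=\Tor_i^P(M,\m_P)=\Tor^P_{i+1}(M,k).\]
The map $k\to\m_P/f_1\m_P$ given by $1\mapsto f_1$ is split, by any functional on $\m_P/\m_P^2$ taking $f_1$ to $1$. So $\Tor_i^{P'}(M,k)$ is a summand of $\Tor_{i+1}^P(M,k)$.

Repeating this $a+\delta$ times gives $\Tor_1^R(M,k)=0$. The kernel of a minimal surjection $R^m\to M$ is then zero, by Nakayama's lemma for profinite modules.
\end{proof}

\section{Allowing ramification at infinitely many primes}\label{infinite}

Fix a sufficient datum $\cQ$. Taking limits over finite $Q\subset\cQ$, put
\[\Delta=\varprojlim\Delta_Q,\qquad\Lambda=W[[\Delta]],\qquad\R=\varprojlim\R_Q,\qquad\cF_\infty=\mathrm{hocolim}\,\cF_Q.\]
Write $\R[[\Delta^\bullet]]$ for the completed bar construction of $\R\leftarrow\Lambda\to W$. It is a simplicial profinite ring. The following theorem does not use the hypotheses of \S\ref{hyp}.

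\begin{theorem}\label{galois}
\begin{enumerate}[(i)]
\item We have $\cF_\infty\simeq\Spf\R$. The ring $\R$ is $p$-torsion-free, and
\[\R\cong\Lambda[[x_1,\dots,x_a]]/(f_1,\dots,f_{a+\delta})\]
with $f$ Koszul regular.
\item There is a natural equivalence $\cR\simeq\R[[\Delta^\bullet]]$.
\item If $H^2(F_v,\g)=0$ for all $v\in\Sigma$, then $f$ is a regular sequence, linearly independent in the cotangent space.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{A presentation.} The functor $\cF_\infty$ is pro-representable by the derived Schlessinger criterion \cite[\S4.6]{GV}; let $\cR_\infty$ represent it. Then $\pi_0\cR_\infty=\R$. By \eqref{cart}, the homotopy fiber of $\cF_\infty\to\Spf\Lambda$ is $\cF_\emptyset$, so the relative tangent complex is $\tg\cR$.

A map of pro-simplicial rings with finite-dimensional relative tangent cohomology is obtained by attaching one $i$-cell for each basis vector in degree $i$ \cite[Corollary 4.5]{GV}. So by \eqref{euler}, $\cR_\infty$ is the derived quotient of $P=\Lambda[[x_1,\dots,x_a]]$ by elements $f_1,\dots,f_{a+\delta}$, where $a=\dim\tg^0\cR$.

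The homotopy groups of $\cR_\infty$ are therefore the systems of finite groups $H_i(f;P/J)$, with limit $H_i(f;P)$. Such a system is pro-zero if its limit is zero. By \cite[Proposition 4.3]{GV}, assertion (i) follows once we know that $\pi_i\cR_\infty=0$ for $i>0$ and that $\pi_0\cR_\infty$ has no $p$-torsion.

\emph{Framing.} For $v\in\Sigma$, let $\cF_v$ and $\cF_v^\Box$ be the local derived deformation functors, unframed and framed. Put
\[\cF_\infty^\Box=\cF_\infty\times^h_{\prod\cF_v}\textstyle\prod\cF_v^\Box.\]
Its relative tangent complex over $\cF_\infty$ is finite-dimensional and in degree $0$. So it is represented by a power series ring $\cR_\infty^\Box$ over $\cR_\infty$, and it suffices to prove the two assertions for $\cR_\infty^\Box$.

The usual framed deformation ring at $v\nmid p$ is a $W$-flat complete intersection of relative dimension $\dim G$ \cite{DHKM}. By \cite[Lemma 7.5]{GV} it represents $\cF_v^\Box$. Let $B_0$ be the completed tensor product of these rings.

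Let $\mathfrak s_Q$ be the fiber of $\tg\cF_Q\to\bigoplus_{v\in\Sigma}\tg\cF_v$. The relative tangent complex of $\cF_\infty^\Box\to\Spf B_0[[\Delta]]$ is $\mathfrak s_\emptyset$. By Poitou--Tate duality \cite[Appendix B]{GV} its cohomology vanishes above degree $1$, and $\mathfrak s^1_\emptyset$ is dual to $\Sel^*$. Hence $\cR_\infty^\Box$ is the derived quotient of $B[[\Delta]]$ by $h=\dim\Sel^*$ elements $f_i^\Box$, where $B$ is a power series ring over $B_0$.

\emph{The linear terms.} Restricted to the coordinates of $\Delta_Q$, the matrix $(\partial_\alpha f_i^\Box)$ is the connecting map in the exact sequence
\[\Hom(\Delta_Q,k)\longrightarrow\mathfrak s^1_\emptyset\longrightarrow\mathfrak s^1_Q\]
coming from \eqref{cart}. No condition is imposed at $Q$ in $\mathfrak s_Q$. So the dual of the second arrow has image among the classes of $\Sel^*$ that are trivial at every place of $Q$.

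Given $N$, sufficiency provides a $Q$, consisting of places with $\mathrm Nv\equiv1\pmod{p^N}$, for which no nonzero such class exists. The connecting map is then onto. Thus Lemma \ref{koszul} applies to $f^\Box$, both over $B$ and over $B/p$. The first application shows that $\cR^\Box_\infty$ has no higher homotopy. Since $B$ is $W$-flat, the second shows that its $\pi_0$ has no $p$-torsion. This proves (i).

By (i), $\cF_\emptyset$ is the homotopy fiber of $\Spf\R\to\Spf\Lambda$. By \cite[\S3.2]{GV} it is represented by the system of the $A\otimes^L_{\Lambda_Q}W$, where $A$ runs over finite quotients of the $\R_Q$. The bar construction $A[\Delta_Q^\bullet]$ computes this tensor product, which gives (ii).

In the situation of (iii), the map $\mathfrak s^1_\emptyset\to\tg^1\cR$ is onto. So the unframed sequence $f$ satisfies the hypothesis of Lemma \ref{koszul} as well, and both assertions follow.
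\end{proof}

\section{The action on chains}\label{action}

Put $C_\infty=\varprojlim C_Q$ and $M=\varprojlim H_q(C_Q)$. Inverse limits of profinite modules are exact, so $M=H_q(C_\infty)$.

\begin{theorem}\label{main}
Assume \textup{(V), (H1), (H2)}, and let $\cQ$ be a sufficient datum.
\begin{enumerate}[(a)]
\item We have $H_i(C_\infty)=0$ for $i\ne q$. The $\R$-module $M$ is $p$-torsion-free, and the diamond operators act on it through $\Lambda\to\R$.
\item There is a natural equivalence $C\simeq M[[\Delta^\bullet]][q]$. This makes $C$ a module over $\cR\simeq\R[[\Delta^\bullet]]$.
\item This structure is independent of $\cQ$ up to a contractible choice. The induced map $\pi_0\cR\to\End_{D(W)}(C)$ matches Frobenius elements with Hecke operators.
\item If $H^2(F_v,\g)=0$ for all $v\in\Sigma$, then $C\simeq\cR^{\oplus m}[q]$ for some $m$.
\item Under the assumptions of \cite[Theorem 14.1]{GV}, the action on homology is the one constructed there.
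\end{enumerate}
\end{theorem}

\begin{proof}
(a) Choose minimal free models of the $C_Q$ along a cofinal sequence. By \eqref{descent} each is the base change of the next. Their limit is a minimal complex $E\simeq C_\infty$ of finite free $\Lambda$-modules, with $E\otimes_\Lambda\Lambda_Q\simeq C_Q$. By (V) it lies in degrees $[q,q+\delta]$.

Write $\R=P/(f)$ as in Theorem \ref{galois}. Consider the continuous $\Lambda$-algebra maps
\[P\longrightarrow\End_{D(\Lambda_Q/p)}(E\otimes_\Lambda\Lambda_Q/p)\]
that kill $(f)^e$. They form a finite set. This set is nonempty by (H1): lift the images of the $x_i$ from $\T_Q/J_Q$ to $\T_Q$. As $Q$ varies, these sets form an inverse system, whose limit is nonempty. By compactness, the endomorphism ring of $E/p$ is the limit of the displayed endomorphism rings. So $P/p$ acts on $E/p$, and $(f)^e$ acts as zero.

Since $\R$ has no $p$-torsion, $f$ is Koszul regular in $P/p$. Lemma \ref{acyclic}, applied over $\Lambda/p$, shows that $E/p$ has homology only in degree $q$. Hence $M[p]=0$, and $H_i(E)=0$ for $i>q$ by Nakayama's lemma.

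By (H2), $\R$ acts on $M$, commuting with $\Delta$. Let $\gamma\in\Delta_v$ have image $\theta(\gamma)$ in $\R$. The automorphism $u=\theta(\gamma)\gamma^{-1}$ of $M$ has finite order, and $(u-1)^e=0$ by (H1) and (H2). Since $M$ is torsion-free, $u=1$. The groups $\Delta_v$ generate $\Delta$ topologically, so (a) follows.

(b) The completed bar construction computes derived $\Delta$-coinvariants of profinite modules. By (a) and the equivalence $E\otimes_\Lambda W\simeq C$, both natural maps in
\[M[[\Delta^\bullet]][q]\longleftarrow(\tau_{\ge q}C_\infty)[[\Delta^\bullet]]\longrightarrow C\]
are quasi-isomorphisms.

(c) An inclusion of sufficient data induces compatible maps on $\Delta$, $\R$ and $M$. It therefore induces a map of the pairs of bar constructions, respecting their identifications with $\cR$ and $C$. We obtain a map from the poset of sufficient data to the space of $\cR$-module structures on $C$. It remains to see that this poset is weakly contractible.

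Let $\cQ_1,\dots,\cQ_s$ be sufficient. Sufficiency consists of countably many requirements, each met by infinitely many primes. Choosing primes alternately, we find a sufficient $\cQ_0$ such that each $\cQ_i'$ is sufficient, where $\cQ_i'$ is obtained by deleting from $\cQ_i$ the primes of $\cQ_0$. The inclusions
\[\cQ_i\supset\cQ'_i\subset\cQ_i'\cup\cQ_0\supset\cQ_0\]
are natural in $\cQ_i$. So every finite subposet is null-homotopic in the whole poset, as required.

To treat a Hecke operator at $v\notin S$, delete from $\cQ$ all places of the same residue characteristic. The operator then acts on $C_\infty\simeq M[q]$ as the corresponding element of $\R$. It therefore acts in this way on $C$.

(d) By (a), $E[-q]$ is a free resolution of $M$ over $\Lambda$ of length at most $\delta$. Theorem \ref{galois}(iii) and Lemma \ref{free} give $M\cong\R^{\oplus m}$. Now apply the bar construction.

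(e) The action of \cite{GV} is defined by identifying $\pi_*\cR$ and $H_{q+*}(C)$ with the inverse limits of
\[\Tor_*^{\bar\Lambda_N}(\bar\R_N,W/p^N)\quad\text{and}\quad\Tor_*^{\bar\Lambda_N}(\bar M_N,W/p^N).\]
Here $\bar\Lambda_N$, $\bar\R_N$, $\bar M_N$ are finite quotients of $\Lambda_{Q_N}$, $\R_{Q_N}$, $H_q(C_{Q_N})$, for certain finite data $Q_N$. The maps to the $N$th terms come from \eqref{cart} and \eqref{descent} by truncation.

Enlarge $Q_N$ to a sufficient datum, as (c) permits. These maps are then induced by the maps of bar constructions coming from $\Lambda\to\bar\Lambda_N$, $\R\to\bar\R_N$ and $M\to\bar M_N$. So they respect our action, for every large $N$, and the two actions agree.
\end{proof}

\section{Lifting the highest cohomology group to $\mathrm U(n,n)$}\label{lift}

From now on we are in Case II. We enlarge $k$ freely, which does not affect the hypotheses to be verified. Put $d=gn^2=2q+\delta+1$.

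For an $n$-dimensional representation $\rho$ of $\Gamma_F$ over a ring $A$, define
\[\rho'(\sigma)=\epsilon^{1-2n}(\sigma)\,{}^t\rho(\sigma^c)^{-1},\qquad D(\rho)=\Hom_A(\rho,\rho').\]
We extend $D(\rho)$ to $\Gamma_{F^+}$ by letting $c$ act as $x\mapsto-{}^tx$. The invariants of $c$ then have rank $n(n-1)/2$. Write $D=D(\rb)$.

\subsection{Review of ordinary cohomology}
Let $K_p(b)$ be the group of matrices that are upper unipotent modulo $p^b$, with $b\ge1$. For any neat tame level $K^p$ and coefficients $V$, write
\[H^i(K^p,b;V)=H^i(Y(K^pK_p(b)),V)^{\ord}_{\rb},\]
where the subscript localizes at the spherical eigensystem of $\rb$. The $U_p$-operators and diamond operators define characters $\chi_{v,1},\dots,\chi_{v,n}$ of $\Gamma_{F_v}$, for $v\mid p$, with values in the Hecke algebra. We use the following facts from Hida theory \cite[\S6]{KT}, \cite[\S5.2]{ACC}.
\begin{itemize}
\item For $b\ge m$, the Hecke module $H^i(K^p,b;V_\mu/p^m)$ with its characters $\chi_{v,i}$ is independent of the weight $\mu$.
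\item The ordinary complex at a lower level, or at Iwahori level, is obtained from the one at level $K_p(b)$ by taking derived coinvariants of diamond operators.
\end{itemize}
By \cite[Theorem 6.1.4]{CGH}, since $p$ splits completely and $\rb$ is absolutely irreducible, each of these localized Hecke algebras carries a lift of $\rb$ whose Frobenius polynomials, away from the bad residue characteristics, are the Hecke polynomials. No nilpotent ideal is involved.

Let $j$ be the largest integer such that $H^j(K^p,1;k)\ne0$ for some $K^p$. By Nakayama's lemma, all the groups above vanish in degrees greater than $j$. So in degree $j$ reduction modulo $p^m$ is surjective, and so are the trace maps between levels at $p$.

We may shrink $K^p$ by an index prime to $p$, since the old cohomology is then a summand of the new. Take pro-unipotent Iwahori subgroups above two auxiliary primes that split in $F$ and are primitive roots modulo $p$. In this way we may arrange that $K^p$ is the intersection of the Siegel Levi of $\mathrm U(n,n)$ with a neat tame level, decomposed with respect to the Siegel parabolic. Call such a $K^p$ \emph{small}.

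\begin{Lemma}\label{filt}
Let $A$ be a finite local ring, and let $\psi_1,\dots,\psi_s:\Gamma\to A^\times$ be characters with distinct reductions. Let $I_i\subset A[\Gamma]$ be the kernel of $\psi_i$. On finite $A[\Gamma]$-modules $E$ killed by $I_1\cdots I_s$, the functors $\mathrm{Fil}_iE=I_{i+1}\cdots I_sE$ are exact. The group $\Gamma$ acts on $\mathrm{gr}_iE$ by $\psi_i$, and $\mathrm{gr}_iE$ is free over $A$ if $E$ is.
\end{Lemma}
\begin{proof}
The composition factors of $\mathrm{Fil}_iE$ are among $\bar\psi_1,\dots,\bar\psi_i$, and those of the quotient are among the other characters. So the length of $\mathrm{Fil}_iE$ is additive in $E$. Since $\mathrm{Fil}_i$ preserves injections and surjections, it is exact. It follows that $\mathrm{gr}_i(E\otimes_AN)=\mathrm{gr}_i(E)\otimes_AN$ for finite $A$-modules $N$, which gives flatness.
\end{proof}

\subsection{A preliminary twist}
\begin{Lemma}\label{twist}
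Let $\mathcal P$ be a finite set of rational primes containing those below $S$. There is a Dirichlet character $\psi$, of order prime to $p$ and of prime conductor $u\notin\mathcal P$, such that after replacing $\rb$ by $\rb\otimes\psi$:
\begin{itemize}
\item[(T1)] $\rb\oplus\rb'$ is decomposed generic.
\item[(T2)] For $v$ above $\mathcal P\cup\{u\}$, no composition factor of $D|_{\Gamma_{F_v}}$ is $1$ or $\bar\epsilon$.
\item[(T3)] The image of $\Gamma_{F(\zeta_p)}$ in $\GL(D)$ is absolutely irreducible and has no nontrivial $p$-group quotient. It contains a nontrivial scalar, and an element $\tau$ with $\dim D/(\tau-1)D=1$.
\end{itemize}
\end{Lemma}
\begin{proof}
Add to $\mathcal P$ a prime $l$ as in condition (b) of \S\ref{setup}. Let $\nu$ be a large prime, and put $m=2\nu\,|k^\times|$. By Kummer theory and Chebotarev's theorem there is a prime $u\equiv1\pmod m$, split completely in $F$, modulo which no element of $\mathcal P$ is a $\nu$th power. Take $\psi$ of conductor $u$ and order $m$.

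The twist multiplies $D$ by $\psi^{-2}$. Above $\mathcal P$, the value $\psi^2(\Frob_v)$ has order divisible by $\nu$. So it lies outside the original field $k$, which contains all the untwisted eigenvalues. This gives (T1), and (T2) above $\mathcal P$.

Above $u$, inertia acts on $D$ through all scalars in the image of $\psi^2$, and these include $k^\times$. This gives (T2) above $u$. Together with condition (a), it gives (T3).
\end{proof}

Multiplication by $\psi\circ\det$ shows that the twist does not change $j$. By (T2) and condition (c), the $2n$ characters of $\rb\oplus\rb'$ at each $v\mid p$ are distinct.

\subsection{Input from the unitary group}
Let $S'$ consist of all places above a finite set of primes containing those below $S$, together with finitely many pairs $\{v,v^c\}$ above primes split in $F_0$. Let $K^p$ be small and hyperspecial outside $S'$. Let $\tilde Y$ be the manifold for $\mathrm U(n,n)/F^+$ whose level corresponds to $K^pK_p(b)$. It has complex dimension $d$.

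We localize its ordinary cohomology at $\rb\oplus\rb'$, and omit this from the notation. Its Hecke algebra has characters $\psi_{v,1},\dots,\psi_{v,2n}$ for $v\mid p$. A Kostant representative $w=(w_{\bar v})$ for the Siegel parabolic is an $(n,n)$-shuffle for each of the $g$ places $\bar v\mid p$ of $F^+$. Its length $\ell(w)=\sum\ell(w_{\bar v})$ can take any value in $[0,d]$. A dominant weight $\tilde\lambda$ gives a weight $\lambda_w=w\cdot\tilde\lambda$ of $\GL_n/F$ by the dot action. We assume (T1) and quote three results.

\begin{itemize}
\item[(U1)] \cite[Theorem 5.4.3]{ACC} The Satake transform induces a homomorphism from the Hecke algebra of $H^d(\partial\tilde Y,V_{\tilde\lambda})$ to that of $H^{d-\ell(w)}(K^p,b;V_{\lambda_w})$. It sends the Hecke polynomials to those of $\rho\oplus\rho'$. It sends $\psi_{v,1},\dots,\psi_{v,2n}$ to the characters $\chi_{v,i}$ and $\chi'_{v,i}=\epsilon^{1-2n}(\chi^c_{v^c,n+1-i})^{-1}$, arranged by increasing Hodge--Tate weight. In this list a $\chi'$ precedes a $\chi$ for exactly $\ell(w_{\bar v})$ pairs.
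\item[(U2)] \cite{CS}, \cite[Theorem 4.3.3]{ACC} The group $H^d(\tilde Y,V_{\tilde\lambda})$ is torsion-free and surjects onto $H^d(\partial\tilde Y,V_{\tilde\lambda})$.
\item[(U3)] \cite[Theorems 2.3.3 and 2.4.11, and \S5.4]{ACC} Suppose that no $\lambda_w$ is the weight of a cuspidal representation. Then the Hecke algebra of $H^d(\tilde Y,V_{\tilde\lambda})[1/p]$ is reduced, and its $\overline\Q_p$-points come from cusp forms. Each point has a $2n$-dimensional Galois representation $r$, unramified outside $S'$. At $v\mid p$ it is upper triangular with diagonal $\psi_{v,1},\dots,\psi_{v,2n}$, and these characters have the Hodge--Tate weights prescribed by $\tilde\lambda$, in increasing order.
\end{itemize}
If such an $r$ is irreducible, then by \cite[Theorem 1.2]{BC2} it has a perfect \emph{symmetric} pairing with
\begin{equation}\label{pairing}
\langle r(\sigma)x,r(\sigma^c)y\rangle=\epsilon^{1-2n}(\sigma)\langle x,y\rangle.
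\end{equation}

\subsection{Consequences for Galois representations}
\begin{Proposition}\label{ribet}
Assume \textup{(T1)}, and \textup{(T2)} at $p$. Let $\phi$ be a homomorphism from the Hecke algebra of $H^j(K^p,b;W/p^m)$ to a finite local $W$-algebra $A$ with residue field $k$. Let $\rho:\Gamma_F\to\GL_n(A)$ be the associated representation, and let $\ell(w)=d-j$.
\begin{enumerate}[(i)]
\item $\rho$ is unramified outside $S'$. At each $v\mid p$ it is upper triangular, with diagonal $\phi(\chi_{v,1}),\dots,\phi(\chi_{v,n})$.
\item Interlace the filtrations of $\rho$ and $\rho'$ as in \textup{(U1)}, and let $D_v^w(\rho)\subset D(\rho)$ be the module of filtered maps; it is a summand of rank $\ell(w_{\bar v})$. Let $\Sel_w(\rho)\subset H^1(F^+,D(\rho))$ consist of the classes unramified outside $S'$ that vanish in $H^1(F_v,D(\rho)/D_v^w(\rho))$ for all $v\mid p$. If $A$ is a quotient of $k[[t]]$, then
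\[\mathrm{length}\,\Sel_w(\rho)\ge\mathrm{length}\,A.\]
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Lifting.} Take $\tilde\lambda$ to be $(a,0,\dots,0)$ at one place $\bar v\mid p$, with $a$ large, and $0$ at the others. Since $g\ge2$, for every Kostant representative $w'$ the integer
\begin{equation}\label{impure}
\textstyle\sum_i(\lambda_{w',v,i}+\lambda_{w',v^c,i})
\end{equation}
is not the same for all $v\mid p$. So $\lambda_{w'}$ admits no algebraic central character, and (U3) applies.

We may increase $b$ so that $b\ge m$. By the choice of $j$, the group $H^j(K^p,b;V_{\lambda_w})$ surjects onto $H^j(K^p,b;W/p^m)$. By (U1) and (U2), $\phi$ gives a local homomorphism $\tilde\T\to A$, where $\tilde\T$ is a local factor of the Hecke algebra of $H^d(\tilde Y,V_{\tilde\lambda})$. The ring $\tilde\T$ is reduced and finite flat over $W$. By (U3) there is a representation
\[r:\Gamma_{S'}\to\GL_{2n}(\tilde\T\otimes_W\overline\Q_p)\]
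with trace in $\tilde\T$. This trace maps to $\mathrm{tr}\,\rho+\mathrm{tr}\,\rho'$ in $A$.

Every specialization of $r$ is irreducible. Otherwise it has a constituent $r_1$ lifting $\rb$. Since the residual characters at $p$ are distinct, (U1) shows that $r_1$ has the Hodge--Tate weights belonging to $\lambda_w$. For a Hodge--Tate character of a CM field, the sum of the weights at $v$ and $v^c$ is independent of $v$. Applied to $\det r_1$, this contradicts the variation of \eqref{impure}.

\emph{The matrix algebra.} Let $\mathsf E=\tilde\T[r(\Gamma_{S'})]$. Taking adjoints for \eqref{pairing} defines an anti-involution of $\mathsf E$, with $\sigma^*=\epsilon^{1-2n}(\sigma)(\sigma^c)^{-1}$. The representations $\rb$ and $\rb'$ are absolutely irreducible and distinct. By \cite[Theorem 1.4.4 and Lemma 1.8.2]{BC1},
\[\mathsf E=\begin{pmatrix}M_n(\tilde\T)&M_n(B')\\M_n(B)&M_n(\tilde\T)\end{pmatrix},\]
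where we may take matrix units $e_{il}$ for the first block and $e_{li}^*$ for the second. Here $B=e_{11}^*\mathsf Ee_{11}$ is a finite $\tilde\T$-module. It is faithful, because $\tilde\T$ is reduced and flat and every specialization of $r$ is irreducible.

The involution is trivial on $B$. Indeed, in any specialization an element $\beta\in B$ is determined by $\langle\beta x,x\rangle$, where $x$ spans the image of $e_{11}$. By symmetry of the pairing, $\langle\beta^*x,x\rangle=\langle\beta x,x\rangle$. Consequently the lower left block $\beta(y)\in M_n(B)$ of an element $y\in\mathsf E$ satisfies
\begin{equation}\label{sym}
\beta(y^*)={}^t\beta(y).
\end{equation}
Since the trace decomposes over $A$, the ideal $BB'$ maps to zero in $A$, and the diagonal blocks become $\rho$ and $\rho'$ \cite[Proposition 1.5.1]{BC1}. So each $\varphi\in\Hom_{\tilde\T}(B,A)$ defines an $\mathsf E$-module
\[E_\varphi:\quad y\longmapsto\begin{pmatrix}\rho(y)&0\\\varphi\beta(y)&\rho'(y)\end{pmatrix}.\]
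The map $\varphi\mapsto[E_\varphi]\in H^1(\Gamma_{S'},D(\rho))$ is injective \cite[Theorem 1.5.5]{BC1}.

\emph{Local conditions.} For $v\mid p$, the product $I_1\cdots I_{2n}$ formed from the $\psi_{v,i}$ vanishes in $\mathsf E$, because $r$ is triangular. So Lemma \ref{filt} applies to $\rho$, $\rho'$ and $E_\varphi$. Applied to $\rho$, it proves (i).

It also shows that $0\to\rho'\to E_\varphi\to\rho\to0$ is strictly exact, with free graded pieces. This sequence therefore has a filtered $A$-linear splitting. The cocycle of $\Gamma_{F_v}$ defined by that splitting takes values in $D_v^w(\rho)$.

By \eqref{sym}, the cocycle $z(\sigma)=\varphi\beta(\sigma)\rho(\sigma)^{-1}$ satisfies $z(\sigma^c)=-{}^tz(\sigma)$. So its class is $c$-invariant and descends to $F^+$. We have embedded $\Hom_{\tilde\T}(B,A)$ in $\Sel_w(\rho)$.

Since $B$ is faithful, its Fitting ideal is zero, and hence so is that of the $A$-module $B\otimes_{\tilde\T}A$. If $A$ is a quotient of $k[[t]]$, this module and its $A$-dual have length at least that of $A$. This proves (ii).
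\end{proof}

\section{Verification of the hypotheses. Conclusions}\label{verify}

\subsection{Vanishing}
\begin{Proposition}\label{top}
We have $j\le q+\delta$.
\end{Proposition}
\begin{proof}
Suppose that $j>q+\delta$, so that $d-j\le q$. Choose a small $K^p$ with $H^j(K^p,1;k)\ne0$. Twist as in Lemma \ref{twist}, with $\mathcal P$ containing the primes of the level, and shrink $K^p$ at $u$ accordingly. Let $S_2$ be the set of places above $\mathcal P\cup\{u\}$.

Fix a Hecke-equivariant quotient $H^j(K^p,1;k)\to k$ and a $w$ of length $d-j$. These define the group $X=\Sel_w(\rb)$. Let $X^*\subset H^1(F^+,D^*(1))$ be the dual Selmer group.

\emph{Step 1: the Euler characteristic.} By (T2), $D$ has no local cohomology at the places of $S_2$ prime to $p$. For $v\mid p$, (T2) shows that $H^0(F_v,D)=0$ and that the local condition has dimension $\ell(w_{\bar v})$. Neither $D$ nor $D^*(1)$ has global invariants. The Greenberg--Wiles formula gives
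\[\dim X-\dim X^*=\ell(w)-g\,n(n-1)/2=d-j-q\le0.\]
Put $s=\dim X$. By Proposition \ref{ribet}(ii) with $A=k$, we have $s\ge1$.

\emph{Step 2: auxiliary primes.} Choose $N$ with $p^N>2sn^2$. Let $L$ be obtained from $F(\zeta_{p^N})$ by adjoining the $p^N$th roots of all $x\in F^\times$ whose ideal is a $p^N$th power. This is a finite $p$-extension of $F(\zeta_p)$.

We claim that, given nonzero $\xi\in X$ and $\xi^*\in X^*$, there are infinitely many places $v$ of $F$ of degree one, split in $L$, such that $\dim D/(\Frob_v-1)D=1$ and both classes are nonzero at $v$.

Let $\Omega/L$ be the extension cut out by $D$. By (T3), $\mathrm{Gal}(\Omega/F(\zeta_p))$ is the product of a $p$-group with the image in $\GL(D)$. It has a central element acting on $D$ by a nontrivial scalar. So $\xi$ and $\xi^*$ restrict to nonzero homomorphisms on $\Gamma_\Omega$. By irreducibility, their images span $D$ and $D^*(1)$.

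Lift $\tau$ to $\Gamma_L$. The set of $\gamma\in\Gamma_\Omega$ with $\xi(\gamma\tau)\in(\tau-1)D$ is empty or a coset of a subgroup of index at least $p$. The same holds for $\xi^*$. Since $p>2$, these two sets do not cover $\Gamma_\Omega$, and Chebotarev's theorem proves the claim.

Apply the claim $s$ times, each time to classes that vanish at the places already chosen. This is possible because $\dim X^*\ge s$. We obtain a set $Z$ of $s$ places, of distinct residue characteristics, such that
\[X\xrightarrow{\ \sim\ }\bigoplus_{v\in Z}H^1_{\mathrm{ur}}(F_v,D),\qquad X^*\twoheadrightarrow\bigoplus_{v\in Z}H^1_{\mathrm{ur}}(F_v,D^*(1)).\]
By the second property and Poitou--Tate duality, allowing ramification at $Z$ does not enlarge $X$.

\emph{Step 3: a twist of large order.} Each $v\in Z$ splits in $L$. So $\F_v^\times/p^N\cong\Z/p^N$ injects into the ray class group of conductor $v$ modulo $p^N$, and is a direct summand of it. Hence there is a character $\kappa:\Gamma_F\to\Z/p^N$, unramified outside $Z$ and totally ramified at each place of $Z$. Regard $\kappa$ as valued in the units of
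\[A=k[\Z/p^N]=k[t]/(t^{p^N}),\]
and put $\rho=\rb\otimes\kappa$.

Let $K_1^p\subset K^p$ be cut out, at each place of $Z$, by the kernel of $\kappa\circ\det$. The quotient is a $p$-group, whose group algebra surjects onto $A$. Since $j$ is the top degree, we obtain surjections
\[H^j(K_1^p,1;k)\twoheadrightarrow H^j(K^p,1;k)\otimes A(\kappa\circ\det)\twoheadrightarrow A.\]
The Hecke algebra acts on the last module by a homomorphism $\phi$ whose Galois representation is $\rho$. By Proposition \ref{ribet}, with $S'=S_2\cup Z\cup Z^c$, the group $\Sel_w(\rho)$ has length at least $p^N$.

\emph{Step 4: an upper bound.} We have $D(\rho)=D\otimes A((\kappa\kappa^c)^{-1})$. At $v\in Z$, the inertia invariants of $D(\rho)$ are $D(\rho)[t]\cong D$, and the coinvariants are $D(\rho)/t$. So $H^1(F_v,D(\rho))$ has length at most $2n^2$.

We claim that $\Sel_w(\rho)$ injects into $\bigoplus_{v\in Z}H^1(F_v,D(\rho))$. If not, the kernel contains a nonzero class killed by $t$. Since $H^0(F^+,D)=0$, this class comes from some $\xi\in H^1(F^+,D(\rho)[t])$. By (T2), $\xi$ satisfies the local conditions at $p$. By Step 2 it then lies in $X$, and in particular it is unramified at $Z$.

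At $v\in Z$, the class $\xi$ is the coboundary of an element $y\in D(\rho)$. As $\xi$ is unramified, inertia fixes $y$. So $y\in D(\rho)[t]$, and $\xi$ is already trivial in $H^1(F_v,D)$. By Step 2 we get $\xi=0$, which proves the claim.

Thus $p^N\le2sn^2$, contrary to the choice of $N$.
\end{proof}

\subsection{The unconditional theorem}
\begin{theorem}\label{uncond}
In Case II, hypotheses \textup{(V), (H1)} and \textup{(H2)} hold. Hence $C$ is canonically a module over the ordinary derived deformation ring $\cR$. If $H^2(F_v,\g)=0$ for all $v\in\Sigma$, then $C\simeq\cR^{\oplus m}[q]$.
\end{theorem}
\begin{proof}
(V) By Hida theory and Poincar\'e duality, it suffices to show that $H^i(K^p,1;k)=0$ for $i\notin[q,q+\delta]$. Proposition \ref{top} gives the upper bound, for every $K^p$.

For the lower bound we dualize. Boundary cohomology vanishes after localizing at $\rb$ \cite[Theorem 4.2]{NT}. Compose the Poincar\'e pairing with the automorphism $\iota(x)={}^tx^{-1}$ of $\GL_n$. The spherical operators and the $U_p$-operators then become self-adjoint. So $H^i(K^p,1;k)$ is dual to the ordinary $\rb$-part of the cohomology in degree $2q+\delta-i$, at level $\iota(K^p)\,\iota(K_p(1))$.

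The ordinary parts at the levels $\iota(K_p(1))$ and $K_p(1)$ agree. Indeed, both agree with the ordinary part at principal level $p$, by pull-back in the first case and push-forward in the second, since a power of $U_p$ factors through each of these maps. The upper bound for $\iota(K^p)$ now gives the lower bound for $K^p$.

(H1) By \cite[Theorems 3.1.1 and 5.5.1]{ACC}, there is an ideal $J_Q$, of nilpotence degree bounded in terms of $n$ and $g$, and a lift $\rho$ of $\rb$ to $\T_Q/J_Q$ with the following properties.
\begin{itemize}
\item It is unramified outside $S\cup Q$ and matches the Hecke polynomials.
\item At $v\mid p$ it is killed by the product $I_1\cdots I_n$ formed from the $\chi_{v,i}$.
\item At $v\in Q$ it has the same characteristic polynomials as the sum of the $n$ characters defined by the Hecke operators at $v$.
\end{itemize}
The cited theorems use Hecke algebras in $D(W)$. Passing to $D(\Lambda_Q)$ keeps the exponent bounded, since the ideal of endomorphisms that vanish on homology has nilpotence degree at most $d$.

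By Lemma \ref{filt}, $\rho$ is ordinary, so it defines a map $\R_Q\to\T_Q/J_Q$. At $v\in Q$, the representation $\rho$ is a sum of residually distinct characters. These must be the characters defined by the Hecke operators. Hence the map is $\Lambda_Q$-linear.

(H2) By Poincar\'e duality, $H_q(C_Q)$ is a summand of $H^{q+\delta}(Y_Q,V_\lambda)^{\ord}$. It is zero unless $j=q+\delta$, so we assume this. Let $\rho$ be the lift of $\rb$ to $\T'_Q$ given by \cite{CGH}, and let $A$ be the image of $\T_Q'$ in $\End(H_q(C_Q)/p^m)$. By Hida theory, $A$ receives a homomorphism from the Hecke algebra of a group $H^j(K_Q^p,b;W/p^m)$, where $K_Q^p$ is the tame level of $Y_Q$.

Make the level small, twist as in Lemma \ref{twist}, and apply Proposition \ref{ribet}(i). We already know that $\rho$ is unramified at the auxiliary primes introduced in these steps. So over $A$ it is unramified outside $S\cup Q$, and it is ordinary with diagonal characters $\chi_{v,i}$. The diamond operators at $p$ act trivially at Iwahori level, so $\chi_{v,i}=\epsilon^{-h_{v,i}}$ on inertia.

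Letting $m\to\infty$ gives a map $\R_Q\to\T'_Q$. The required compatibilities hold because $\R_Q$ is topologically generated by traces of Frobenius elements outside any given finite set.

The remaining assertions follow from Theorem \ref{main}.
\end{proof}

\noindent\textbf{Remark.} In the unobstructed case, it follows that $\pi_0\cR$ is isomorphic to the Hecke algebra of $C$, that $H_*(C)$ is free over $\pi_*\cR$, and that $\pi_i\cR=0$ for $i>\delta$. If a cuspidal representation $\pi$ contributes to $C\otimes\Q$, then specializing $H_q(C)$ at $\pi$ gives $m=\prod_{v\in\Sigma}\dim\pi_v^{K_v}$. When this product is $1$, the shifted chain complex is the derived deformation ring itself.

\end{document}
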